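# Two-point configuration spaces of simply connected manifolds are homotopy invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homotopy equivalent simply connected closed smooth manifolds have homotopy equivalent ordered configuration spaces of two points. For 2-connected manifolds we prove the same for three points. Parametrized Atiyah duality gives a canonical stable version of the required map. For two points there is a single obstruction to destabilizing it. We show that this obstruction is local, and that symmetry forces its local model to vanish.

## 1. Introduction

Let $\mathrm{Conf}_k(M)\subset M^k$ be the space of $k$-tuples of distinct points in a closed manifold $M$. Longoni and Salvatore [LS] showed that its homotopy type is not determined by that of $M$, already for $k=2$. Their examples are lens spaces. For simply connected manifolds, homotopy invariance is a long-standing conjecture; see [CKS] and [Ka, §5]. To my knowledge it has been open even for $k=2$.

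The best previous results are the following.

- Levitt [Le] proved that $\mathrm{Conf}_2$ is a homotopy invariant of 2-connected closed manifolds.
- For simply connected manifolds, Aouina and Klein [AK] proved that the suspension $\Sigma\,\mathrm{Conf}_2$ is a homotopy invariant.
- Cordova Bulens [CB] proved the rational statement for $k=2$ in even dimensions. Campos–Willwacher [CW] and Idrissi [Id] proved the statement for real homotopy types and all $k$.
- The recent preprint [HI] proves invariance of $\mathrm{Conf}_k$ for $c$-connected closed smooth manifolds when $c\ge2$ and $k\le c$. For simply connected manifolds it obtains invariance after truncation.

We settle the two-point case of the conjecture, with no suspension, localization or truncation.

**Theorem A.** *Let $f\colon N\to M$ be a homotopy equivalence of simply connected closed smooth manifolds. Then there is a homotopy equivalence $\mathrm{Conf}_2(N)\to \mathrm{Conf}_2(M)$ covering $f\times f$ up to homotopy.*

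For three points we lower the connectivity required in [HI] from three to two.

**Theorem B.** *If $N$ and $M$ are moreover 2-connected, then there is a homotopy equivalence $\mathrm{Conf}_3(N)\to \mathrm{Conf}_3(M)$ covering $f\times f\times f$ up to homotopy.*

We do not prove the conjecture for general $k$, and we do not claim that these equivalences commute with permutations.

**Method.** Ando, Blumberg and Gepner [ABG] treat parametrized spectra as functors on the base. Following Hu [Hu], they construct Atiyah duality naturally from the cofibre of $M\times M-\Delta\to M\times M$, so that it works coherently in families. We keep this cofibre parametrized over both variables.

Duality then gives a *contractible* space of data, each point of which determines a stable lift of $f\times f$ to configuration spaces (§3). Because the space is contractible, the stable lift can be chosen compatibly with symmetries (§4) or with a decomposition of the manifold (§5). Comparing these two choices shows that the obstruction to an unstable lift vanishes.

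Stable lifts come from the intersection theory of Klein and Williams [KW]. The duality given by the diagonal also appears in work of Klein [Kl] and Naef–Safronov [NS], and the latter use its compatibility with decompositions.

## 2. Preliminaries

Manifolds are smooth. We assume that $N$ and $M$ have dimension $d\ge4$. In lower dimensions a simply connected closed manifold is a point or a sphere, and $f$ is homotopic to a diffeomorphism.

Fibres, limits and colimits are homotopy fibres, limits and colimits. A map is $m$-connected if its fibres are $(m-1)$-connected.

### Obstruction theory

Write $\operatorname{cd}(X,A)\le m$ if $H^i(X,A;L)=0$ for all $i>m$ and all local coefficients $L$. We use three standard facts.

**(O1)** Suppose a map of fibrations over $X$ is $m$-connected on fibres, where $m\ge2$. Given a section of the target and a lift over $A$, there is a natural primary obstruction in $H^{m+1}(X,A;\pi_m(\text{fibre}))$ to extending the lift. The lift extends if $\operatorname{cd}(X,A)\le m$. It also extends if $\operatorname{cd}(X,A)\le m+1$ and the primary obstruction vanishes.

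**(O2)** Let $(X,A)\to B$ be a bundle of pairs with fibre $(Y,Y')$, where $\operatorname{cd}B\le p$ and $\operatorname{cd}(Y,Y')\le q$. The Serre spectral sequence gives $\operatorname{cd}(X,A)\le p+q$ and a natural isomorphism $H^{p+q}(X,A)\cong H^p(B;H^q(Y,Y'))$.

**(O3)** If $N$ is closed and $r$-connected, with $r\in\{1,2\}$, then $\operatorname{cd}(N-x)\le d-r-1$ by Poincaré duality. Hence $\operatorname{cd}\mathrm{Conf}_2(N)\le 2d-r-1$.

**Lemma 2.1.** *Let $g\colon N\to M$ be a homotopy equivalence of simply connected closed manifolds. Any map $N-x\to M-y$ covering $g$ up to a given homotopy is a homotopy equivalence. The induced map $H_*(N,N-x)\to H_*(M,M-y)$ is an isomorphism.*

*Proof.* The punctured manifolds are simply connected. Their homology maps isomorphically to that of $N$ and $M$ in degrees below $d$, and vanishes in the other degrees. Apply Whitehead's theorem and the five lemma. ∎

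### Parametrized spectra

As in [ABG], a *local system* on $X$ is a functor from the fundamental ∞-groupoid of $X$ to spaces or spectra. Its limit $\Gamma(X;E)$ is its space or spectrum of sections. For a map $Y\to X$, let $\Gamma(X,Y;E)$ be the fibre of $\Gamma(X;E)\to\Gamma(Y;E)$.

For $x\in X$ and a spectrum $K$, let $x_!K$ be the left Kan extension of $K$ along $x\to X$. Its value at $x$ is $K\wedge(\Omega_xX)_+$, and its colimit is $K$.

Atiyah duality for a compact manifold $U$ is an equivalence
$$\Gamma(U,\partial U;E)\simeq \operatorname{colim}_U\,(E\wedge S^{-TU}).\tag{1}$$
It is natural in $E$, for codimension-zero inclusions, and in smooth bundles. For $U$ closed and $E=\mathbb S$, it sends $1$ to the Pontryagin–Thom class. See [ABG, §4.3] for constant coefficients and [MS, Chapters 18–19] in general.

### Stabilizing an unbased space

For a space $F$, define $E(F)$ and $e$ by the cofibre sequence
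$$\Sigma^\infty_+F\to \mathbb S\xrightarrow{\,e\,}E(F).$$
For example, $E(S(V))=S^V$ for the unit sphere in a Euclidean space $V$.

Let $PF$ be the space of null-homotopies of $e$. Equivalently, $PF$ is the fibre of $Q(F_+)\to QS^0$ over $1$, where $Q=\Omega^\infty\Sigma^\infty$. There is a natural map $F\to PF$, which a base point identifies with $F\to QF$.

We apply $E$ and $P$ fibrewise to local systems. A *destabilization* of a section of $PF$ is a section of $F$ together with a homotopy from its image to the given section.

**Lemma 2.2.** *Let $F$ and $F'$ be $(n-1)$-connected, with $n\ge2$.*

*(a) The map $F\to PF$ is $(2n-1)$-connected. With $H=H_n(F)$, the group $\pi_{2n-1}$ of its fibre is naturally*
$$(H\otimes H)/(a\otimes b-(-1)^n\,b\otimes a).$$

*(b) If $F\to F'$ is $c$-connected, then $F\to F'\times_{PF'}PF$ is $(c+n-1)$-connected.*

*Proof.* Choose base points. Snaith's splitting [Sn] gives, naturally,
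$$H_*(QF,F)\cong\bigoplus_{j\ge2}\tilde H_*\big((F^{\wedge j})_{h\Sigma_j}\big).$$
The relative Hurewicz theorem gives (a). Naturality extends to unbased maps, since these are homotopic to based ones.

For (b), the maps $F^{\wedge j}\to F'^{\wedge j}$ are $(c+n)$-connected for $j\ge2$. Hence the map from the pushout $R=PF\cup_FF'$ to $PF'$ is $(c+n)$-connected. So $F'\times_RPF\to F'\times_{PF'}PF$ is $(c+n-1)$-connected. By Blakers–Massey, $F\to F'\times_RPF$ is $(c+2n-2)$-connected. ∎

Suppose $n=d-1$ and $H$ is infinite cyclic with generator $h$. Then the group in (a) is
$$\Pi=\begin{cases}\mathbb Z& d\text{ odd},\\ \mathbb Z/2& d\text{ even}.\end{cases}$$
Its generator $h\otimes h$ does not depend on the sign of $h$. Consequently, **in any local system of such spaces, $\Pi$ is a canonically constant coefficient system.** Any map that is an isomorphism on $H_{d-1}$ induces the identity of $\Pi$.

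## 3. The canonical stable lift

Let $U$ be a compact $d$-manifold and $x$ an interior point. Let $U[x]\simeq U-x$ be the blow-up that replaces $x$ by the sphere $S(T_x)$. There is a homotopy pushout square
$$\begin{array}{ccc}S(T_x)&\to&U[x]\\ \downarrow&&\downarrow\\ x&\to&U.\end{array}\tag{2}$$
Let $F^U_x$ be the local system on $U$ of fibres of $U[x]\to U$. These fibres are $(d-2)$-connected. The square gives maps
$$i\colon S(T_x)\to F^U_x(x),\qquad j=E(i)\colon S^{T_x}\to E(F^U_x)(x).$$
Since (2) is a pushout, $j$ induces an equivalence
$$x_!S^{T_x}\simeq E(F^U_x).\tag{3}$$

Call a map $g\colon U\to U'$ of compact $d$-manifolds *admissible* if it is a homotopy equivalence and $g^{-1}(\partial U')=\partial U$. For an interior point $x$, put
$$y=g(x),\qquad F=g^*F^{U'}_y,\qquad E=E(F).$$
On the set of points $z$ with $g(z)\ne y$, the system $F$ has the *tautological section* $z\mapsto g(z)$. This set contains $\partial U$. The tautological section therefore lifts $e$ to a point $t\in\Omega^\infty\Gamma(U,\partial U;E)$.

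Consider the map of spectra
$$\gamma\colon \operatorname{map}(S^{T_x},S^{T_y})\xrightarrow{\,j\,}\operatorname{map}(S^{T_x},E(x))\simeq\Gamma(U,U[x];E)\to\Gamma(U,\partial U;E).$$
The middle equivalence is excision for (2), since $\operatorname{map}(S^{T_x},E(x))=\Gamma(x,S(T_x);E)$.

**Lemma 3.1.** *The map $\gamma$ is an equivalence.*

*Proof.* Since $g$ is a homotopy equivalence, (3) gives $E\simeq x_!S^{T_y}$. Apply (1) to $U$ and to a small disc around $x$. Then $\gamma$ becomes the canonical map
$$S^{T_y}\wedge S^{-T_x}\to\operatorname{colim}_U\big(x_!S^{T_y}\wedge S^{-TU}\big).$$
This is an equivalence by the projection formula. ∎

Let $\mathcal T(g,x)$ be the fibre of $\Omega^\infty\gamma$ over $t$. It is **contractible**. We call its points *Thom data*.

A Thom datum consists of a stable map $\sigma\colon S^{T_x}\to S^{T_y}$ and a path from $\gamma(\sigma)$ to $t$. It determines a lift of $t$ to $\Gamma(U,U[x];E)$. Equivalently, it determines a section $\nu$ of $PF$ over $U[x]$, together with a homotopy over $\partial U$ from $\nu$ to the tautological section. We call $\nu$ a *stable lift*.

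The construction has four properties that we need.

**(T1) Near $x$.** Suppose $u\colon S(T_x)\to F(x)$ destabilizes $\nu$ over $S(T_x)$. Then there is a canonical homotopy $E(u)\simeq j\sigma$. Indeed, both maps are the point of $\Omega^\infty\Gamma(x,S(T_x);E)$ determined by $\nu$.

**(T2) Locality.** Let $U_0\subset U$ and $U_0'\subset U'$ be compact codimension-zero submanifolds. Suppose that $g^{-1}(U_0')=U_0$ and that $g|U_0$ is admissible. For $x\in\operatorname{int}U_0$ there is a map
$$\mathcal T(g|U_0,x)\to\mathcal T(g,x).$$
On stable lifts, it applies $F^{U_0'}_y\to F^{U'}_y$ over $U_0$ and extends by the tautological section over $U-\operatorname{int}U_0$. These maps, with their identifications with the tautological sections, are functorial in the inclusion.

To construct the map, let $E_0$ be the coefficient system for $g|U_0$ and use
$$\Gamma(U_0,\partial U_0;E_0)\to\Gamma(U_0,\partial U_0;E)\simeq\Gamma(U,U-\operatorname{int}U_0;E)\to\Gamma(U,\partial U;E).$$
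This commutes with $\gamma$. It carries $t$ to $t$, because the tautological section of $F$ is defined on all of $U-\operatorname{int}U_0$ and extends the image of the one on $\partial U_0$.

**(T3) Families.** By a *family* over a CW complex $B$ we mean a fibrewise homotopy equivalence $g_b\colon N_b\to M_b$ between smooth bundles of simply connected closed $d$-manifolds.

Let $C(N)\simeq\mathrm{Conf}_2(N)$ be the blow-up of $N\times N$ along the diagonal. It is a bundle over the first factor with fibres $N[x]$. For a family, let $C\to B$ be the bundle with fibres $C(N_b)$.

The spaces $\mathcal T(g_b,x)$ form a local system of contractible spaces over the pairs $(b,x)$. A section exists and is unique up to contractible choice. It gives the *canonical stable lift* $\nu\in\Gamma(C;PF)$. Here $F$ is the pullback along $g_b\times g_b$ of the system of fibres of $C(M_b)\to M_b\times M_b$. By uniqueness, $\nu$ is compatible with base change and with homotopies of $g$.

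**(T4) Symmetry.** The system $F$ and the section $\nu$ descend to $C/\Sigma_2$, where $\Sigma_2$ exchanges the two points.

To see this, first take $B$ to be a point. Let $\lambda_N$ be the normal bundle of the diagonal $\Delta_N$. The squares (2) are the fibres over the first factor of the $\Sigma_2$-equivariant homotopy pushout
$$\begin{array}{ccc}S(\lambda_N)&\to&C(N)\\ \downarrow&&\downarrow\\ \Delta_N&\to&N\times N.\end{array}$$
Taking the limit of $\gamma$ over $x\in N$ therefore gives
$$\Gamma(\Delta_N,S(\lambda_N);g^*S^{\lambda_M})\to\Gamma(N\times N,C(N);E)\to\Gamma(N\times N;E).$$
This description uses only the equivariant squares for $N$ and $M$ and the equivariant map $g\times g$. So the composite is equivariant, and $e$ is a homotopy fixed point of its target.

The fibre over $e$ is thus a contractible $\Sigma_2$-space that maps equivariantly to $\Gamma(C(N);PF)$. Taking homotopy fixed points gives a section over $C(N)/\Sigma_2$. For general $B$, these contractible spaces form a local system on $B\times B\Sigma_2$, and we take a section of it.

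### The obstruction

For a family, (3) gives $H_{d-1}(F)\cong H_0(\Omega M_b)=\mathbb Z$. By Lemma 2.2, the primary obstruction to destabilizing $\nu$ is a class
$$o(g)\in H^{2d-2}(C;\Pi).$$
By (T4), it is the pullback of a class $\bar o(g)\in H^{2d-2}(C/\Sigma_2;\Pi)$. Both classes are natural under base change and invariant under homotopies of $g$.

## 4. Families of spheres

Let $V$ and $V'$ be Euclidean vector bundles of rank $d$ over $B$. Let $\theta\colon S(V)\to S(V')$ be a fibre homotopy equivalence. Its radial extension
$$h(sv)=s\,\theta(v),\qquad |v|=1,\quad 0\le s\le\infty,$$
is a family between the fibrewise one-point compactifications of $V$ and $V'$.

**Proposition 4.1.** *If $B$ is simply connected and $\operatorname{cd}B\le d-2$, then $o(h)=0$.*

*Proof.* The inversions $\rho(sv)=s^{-1}v$ of the source and target commute with $h$. The Borel construction for $\rho$ therefore extends $h$ to a family over $B\times B\mathbb Z/2$. By naturality, $\bar o(h)$ extends over the Borel construction of $C/\Sigma_2$, with constant coefficients $\Pi$. Hence
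$$\rho^*\bar o(h)=\bar o(h).$$

Identify the compactification of $V$ with $S(V\oplus\mathbb R)$, so that $\rho$ is reflection in the last coordinate. The map $w\mapsto(w,-w)$ is a fibre homotopy equivalence $S(V\oplus\mathbb R)\to C$. It commutes with $\rho$ and carries the antipodal map to the exchange of points. By (O2),
$$H^{2d-2}(C;\Pi)=H^{d-2}\big(B;H^d(S^d;\Pi)\big),$$
$$H^{2d-2}(C/\Sigma_2;\Pi)=H^{d-2}\big(B;H^d(\mathbb{RP}^d;\Pi)\big).$$

If $d$ is even, then $\Pi=\mathbb Z/2$ and the map $H^d(\mathbb{RP}^d;\Pi)\to H^d(S^d;\Pi)$ is zero. So $o(h)=0$.

If $d$ is odd, that map is multiplication by $2$ on $\mathbb Z$. Hence $o(h)=2\bar o(h)$ in $H^{d-2}(B;\mathbb Z)$. But $\rho$ has degree $-1$ on $\mathbb{RP}^d$, so $\bar o(h)=-\bar o(h)$. Again $o(h)=0$. ∎

## 5. The obstruction is local

Let $D_s\subset V_b$ and $D'_s\subset V'_b$ be the discs of radius $s$. A family $g$ is *split along $\theta$* if there are fibrewise smooth embeddings $D_4\subset N_b$ and $D_4'\subset M_b$ such that
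$$g_b|D_4=h|D_4,\qquad g_b(N_b-\operatorname{int}D_4)\subset M_b-\operatorname{int}D'_4.$$
Put $W_b=N_b-\operatorname{int}D_1$ and $W'_b=M_b-\operatorname{int}D'_1$. The restrictions of $g_b$ to $D_3$, to $W_b$ and to the annulus $D_3\cap W_b$ are admissible. For $W_b$ this follows from Lemma 2.1.

Let $0$ denote the centre of $D_4$. Define subspaces $Z_b\subset Y_b\subset C(N_b)$ as follows:

- $Y_b$ is the preimage of $(0\times N_b)\cup(N_b\times0)$.
- $Z_b$ is the preimage of $(0\times D_3)\cup(D_2\times0)$.

The space $Y_b$ consists of two copies of $N_b[0]$, glued along the sphere over $(0,0)$. It is a simply connected closed $d$-manifold, and $Z_b\cong S^{d-1}\times[0,1]$ is a neck in it. Let $Z\subset Y\subset C$ be the corresponding bundles over $B$.

**Proposition 5.1.** *Let $B$ be simply connected with $\operatorname{cd}B\le d-2$. If $g$ is split along $\theta$, then $o(g)|_Y=0$.*

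*Proof.* We choose Thom data in three steps, continuously in $b$ and $x$. Each step is possible because the spaces involved are contractible.

1. For $x\in\partial D_2$, choose a datum in $\mathcal T(g_b|D_3\cap W_b,\,x)$.
2. Extend its image under (T2) to data in $\mathcal T(g_b|D_3,\,x)$ for all $x\in D_2$.
3. Extend its image under (T2) to data in $\mathcal T(g_b|W_b,\,x)$ for all $x\in N_b-\operatorname{int}D_2$.

By functoriality, the images in $\mathcal T(g_b,x)$ glue. By (T3), we may use the resulting stable lift $\nu$ to compute $o(g)$. The choices in steps 1 and 2 involve only $V$, $V'$ and $\theta$. We make the same choices for every family split along $\theta$.

The complement $Y_b-\operatorname{int}Z_b$ has two components.

- On $0\times(N_b-\operatorname{int}D_3)$, the datum at the first point comes from $D_3$. The second point is not in the interior of $D_3$.
- On $(N_b-\operatorname{int}D_2)\times0$, the datum at the first point comes from $W_b$. The second point is not in $W_b$.

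In both cases (T2) identifies $\nu$ with the tautological section. So $\nu$ is destabilized over $Y-\operatorname{int}Z$.

Over $Z$, the section $\nu$ is the image of the stable lift $\nu^{\mathrm{loc}}$ for $h\colon D_3\to D_3'$ given by step 2. Let $F^{\mathrm{loc}}$ be the local system of spaces for that map. Its values are homotopy equivalent to $S^{d-1}$, and $F^{\mathrm{loc}}\to F$ is an isomorphism on $H_{d-1}$ by (3).

The section $\nu^{\mathrm{loc}}$ is itself identified with the tautological section over $\partial Z$. Over $0\times\partial D_3$ this identification is part of step 2. Over $\partial D_2\times0$ it comes from step 1 and (T2). By functoriality in (T2), these identifications map to the ones used above for $\nu$.

Let $\kappa\in H^{2d-2}(Z,\partial Z;\Pi)$ be the relative obstruction to destabilizing $\nu^{\mathrm{loc}}$. It depends only on steps 1 and 2. By naturality of primary obstructions, $o(g)|_Y$ is the image of $\kappa$ under
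$$H^{2d-2}(Z,\partial Z;\Pi)\cong H^{2d-2}(Y,Y-\operatorname{int}Z;\Pi)\to H^{2d-2}(Y;\Pi).\tag{4}$$
The map $H^d(Z_b,\partial Z_b;\Pi)\to H^d(Y_b;\Pi)$ is an isomorphism. So (4) is an isomorphism by (O2).

The family $h$ of §4 is also split along $\theta$. Applying the preceding paragraph to $h$, Proposition 4.1 gives $\kappa=0$. Applying it to $g$ gives $o(g)|_Y=0$. ∎

## 6. Splitting a homotopy equivalence

Let $f\colon N\to M$ be as in Theorem A. Scale Riemannian metrics on $N$ and $M$ so that the exponential maps embed discs of radius $4$.

**Proposition 6.1.** *Suppose $N$ is $r$-connected, and that one of the following holds:*

- *$r=1$ and $B\subset N$ is the complement of an open disc;*
- *$r=2$ and $B=N$.*

*Put $V=TN|_B$ and $V'=f^*TM|_B$. Then the constant family $f$ over $B$ is homotopic to a family split along some $\theta\colon S(V)\to S(V')$. The discs are the exponential discs around $b$ and $f(b)$.*

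*Proof.* In both cases $\operatorname{cd}B\le d+2r-4$.

**Step 1: a map of punctured manifolds.** By (O2) and (O3), the bundle over $B$ with fibres $N[b]$ has cohomological dimension at most $2d+r-5\le2d-3$. By Lemma 2.2(a) and (O1), the canonical stable lift of $f$ has a destabilization $s$ on this bundle. Thus $s$ gives maps $N[b]\to M[f(b)]$ covering $f$ up to specified homotopies.

Put $F_b=F^M_{f(b)}(f(b))$. Restricting $s$ to the boundary gives the left-hand map in
$$S(V_b)\xrightarrow{\,u\,}F_b\xleftarrow{\,i\,}S(V'_b).$$
By (3), the cofibre of $E(i)$ is $S^d\wedge\Omega M$. So $i$ is $c$-connected, where $c=d+r-2$.

By Lemma 2.1 and excision, $u$ is an isomorphism on $H_{d-1}$. For each $b$ it is therefore homotopic to $i$ composed with a homotopy equivalence of spheres. In particular, $u$ is also $c$-connected.

**Step 2: lifting $u$ through $i$, continuously in $b$.** Let $G$ be the local system on $F_b$ of fibres of $i$. We need a section of $u^*G$ over $S(V)$. The map $G\to PG$ is $(2c-1)$-connected, and
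$$\operatorname{cd}S(V)\le 2d+2r-5=2c-1.$$
So it suffices to find a section of $u^*PG$. That is, we need a null-homotopy over $B$ of the section $e\in\Omega^\infty\Gamma(S(V_b);u^*E(G))$.

Apply (1) to $S(V_b)$, whose stable tangent bundle is $V_b-1$. We obtain maps
$$\Gamma(S(V_b);u^*E(G))\simeq S^{1-V_b}\wedge\operatorname{colim}_{S(V_b)}u^*E(G)\to S^{1-V_b}\wedge\operatorname{colim}_{F_b}E(G).\tag{5}$$
The spectra $E(G)$ have homotopy only in degrees at least $c+1$, and $u$ is $c$-connected. Hence (5) is $(2c+2-d)$-connected. Since
$$2c+2-d=d+2r-2>\operatorname{cd}B,$$
the map (5) is injective on homotopy classes of sections over $B$.

The last colimit in (5) is the cofibre of $\Sigma^\infty_+i$. By naturality of (1) in the coefficients, (5) sends $e$ to the composite
$$S^{V_b-1}\to\Sigma^\infty_+S(V_b)\xrightarrow{\,u\,}\Sigma^\infty_+F_b\to\operatorname{cofib}(\Sigma^\infty_+i).\tag{6}$$
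The first map is the Pontryagin–Thom class of $S(V_b)$. Up to sign, it is the canonical map $\Sigma^{-1}E(S(V_b))\to\Sigma^\infty_+S(V_b)$.

By (T1), we have $E(u)\simeq E(i)\,\sigma$, continuously in $b$. So the composite of the first two maps in (6) factors through $\Sigma^\infty_+i$ over $B$. Thus (6) is null over $B$. We obtain a fibrewise map $\theta\colon S(V)\to S(V')$ with $u\simeq i\theta$. It has degree $\pm1$ on each fibre.

**Step 3: the split family.** Extend the homotopy $u\simeq i\theta$ to a deformation of $s$. The maps $N[b]\to M[f(b)]$ now restrict to $\theta$ on the boundary, and their homotopies to $f$ are constant there. They therefore descend to a family of maps $N\to M$ homotopic to the constant family $f$.

Finally, use collars to identify the blow-ups with the complements of the open discs of radius $4$, and extend radially over the discs. This changes the family by a homotopy and makes it split along $\theta$. ∎

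## 7. Proof of Theorem A

Let $B\subset N$ be the complement of an open disc centred at a point $p$. It is simply connected, and $\operatorname{cd}B\le d-2$.

By Proposition 6.1, the constant family $f$ over $B$ is homotopic to a split family. By Proposition 5.1 and (T3), the class $o(f)$ lies in the kernel of the map
$$H^{2d-2}(C(N);\Pi)\to H^{2d-2}(Y;\Pi)\tag{7}$$
induced by $Y\subset B\times C(N)\to C(N)$.

We claim that (7) is injective. Apply (O2) to $C(N)\to N$ and compare with $N\times N\to N$. This shows that every class in the source is the restriction of a product $\mu\times a$, where $\mu$ generates $H^d(N;\mathbb Z)$ and $a\in H^{d-2}(N;\Pi)$.

Lift $\mu$ to $H^d(N,N-p)$. Since $p\notin B$, the points of $Y$ whose first coordinate in $N\times N$ is $p$ form the section $b\mapsto(p,b)$ of $Y\to B$. Near this section, $Y$ is the product of a disc around $p$ with $B$. So the pullback of $\mu\times a$ to $Y$ is, up to sign, the Gysin image of $a|_B$ under this section.

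That Gysin map $H^{d-2}(B;\Pi)\to H^{2d-2}(Y;\Pi)$ is an isomorphism by (O2). The restriction $a\mapsto a|_B$ is injective. This proves the claim, and so $o(f)=0$.

Since $\operatorname{cd}C(N)\le2d-2$, fact (O1) gives a map $C(N)\to C(M)$ covering $f\times f$ up to homotopy. By homotopy lifting, we may assume it is a map of bundles over $f\colon N\to M$. It is an equivalence on fibres by Lemma 2.1. Hence it is a homotopy equivalence. ∎

## 8. Proof of Theorem B

Take the split family $g_b$ over $B=N$ given by Proposition 6.1. Define
$$K=\{(b,x):x\in\operatorname{int}W_b\},$$
$$X=\{(b,x,z):(b,x)\in K,\ z\in W_b-x\},$$
$$X^+=\{(b,x,z):(b,x)\in K,\ z\in N-x\}.$$
Then $K\simeq\mathrm{Conf}_2(N)$ and $X\simeq\mathrm{Conf}_3(N)$. Let $A^+\subset X^+$ be the subspace where $z$ lies in the disc $D_1$ around $b$. Let $A=X\cap A^+$, the subspace where $z\in\partial W_b$.

Choose Thom data in $\mathcal T(g_b|W_b,x)$ over $K$. They give a section $\nu_1$ of $PF_1$ over $X$, where $F_1=g_b^*F^{W'_b}_{g_b(x)}$. This section is tautological over $A$.

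By (T2), the image of $\nu_1$ extends to a section $\nu_0$ of $PF_0$ over $X^+$, where $F_0=g_b^*F^M_{g_b(x)}$. This section is tautological over $A^+$.

**Destabilizing $\nu_0$.** By (T3), the homotopy from $g$ to $f$ identifies $(F_0,\nu_0)$ with the pullback of the canonical stable lift of $f$ along
$$q\colon X^+\to\mathrm{Conf}_2(N),\qquad q(b,x,z)=(x,z).$$
The space $A^+$ deformation retracts onto the subspace where $z=b$. So $q|A^+$ is a homotopy equivalence. The tautological destabilization over $A^+$ is therefore pulled back from $\mathrm{Conf}_2(N)$, up to homotopy. Pulling back along $q$ extends it to a destabilization of $\nu_0$ over all of $X^+$.

**Destabilizing $\nu_1$.** We now have a section of $F_0\times_{PF_0}PF_1$ over $X$. Over $A$ it lifts to the tautological section of $F_1$.

Put $y=g_b(x)$. The manifold $M$ is the homotopy pushout of the two $(d-1)$-connected maps
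$$W'_b\leftarrow W'_b-y\to M-y.$$
By Blakers–Massey, $F_1\to F_0$ is $(2d-3)$-connected. By Lemma 2.2(b), the map
$$F_1\to F_0\times_{PF_0}PF_1$$
is $(3d-5)$-connected.

The pair $(X,A)$ is a bundle over $K$ with fibre $(W_b-x,\partial W_b)$. By excision, this fibre has the cohomology of $(N-x,D_1)$. So (O2) and (O3) give
$$\operatorname{cd}(X,A)\le(2d-3)+(d-3)=3d-6.$$
By (O1), the section lifts to $F_1$ over all of $X$.

**The resulting map is an equivalence.** Let $K'$ and $X'$ be the analogous spaces for $M$. The lift gives a map $X\to X'$ covering
$$K\to K',\qquad (b,x)\mapsto(f(b),g_b(x)).$$
This map of bases is an equivalence, because $f$ and each $g_b|W_b$ are equivalences.

On fibres we have maps $W_b-x\to W'_b-y$ covering the equivalence $W_b\to W'_b$. They are compatible with the maps $N-x\to M-y$ given by the destabilization of $\nu_0$. By excision and Lemma 2.1, they induce isomorphisms
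$$H_*(W_b,W_b-x)\to H_*(W'_b,W'_b-y).$$
By the five lemma, the maps on fibres are homology equivalences of simply connected spaces. Hence $X\to X'$ is a homotopy equivalence. It covers $f\times f\times f$ up to homotopy, because $g$ is homotopic to the constant family $f$. ∎
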